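\documentclass[a4paper,11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\Av}{\mathbb{A}_T}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
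\newcommand{\ip}[1]{\langle #1\rangle}

\title{Invariant measures for the driftless stochastic heat equation with strong noise:
a sharp threshold in the plane and unique ergodicity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the equation $\partial_tu-\frac12\Delta u=b(u)\dot W$ on $\R^d$, where $b$ is Lipschitz
and has no zero, and the noise is white in time with a smooth, compactly supported spatial
covariance of integral one. Invariant measures are known to exist when $d\ge3$ and the Lipschitz
constant is small, and they then form a one-parameter family. We show that strong noise produces
an equilibrium of a different kind. Let $d=2$ and suppose that $b(z)^2z^{-2}\log|z|\to\kappa>0$ as
$|z|\to\infty$. Then an invariant measure with a finite fractional moment exists \emph{if and only
if} $\kappa>4\pi$, and its critical moment exponent is $1-4\pi/\kappa$. It is the only spatially
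homogeneous invariant measure with such a moment, and it attracts every solution that starts from a
bounded function or a Dirac mass. Existence, uniqueness and attraction also hold in every dimension
$d\ge3$ when $\liminf|b(z)/z|$ exceeds the very strong disorder threshold of the parabolic Anderson
model.
\end{abstract}

\setcounter{tocdepth}{2}
{\hypersetup{linkcolor=black}\tableofcontents}

\section{Introduction}

The subject of this paper is the \emph{nonlinear stochastic heat equation} (SHE)
\begin{equation}\label{E:SHE}
 \begin{cases}
 \dfrac{\partial u}{\partial t}(t,x)-\dfrac12\Delta u(t,x)=b(u(t,x))\,\dot W(t,x), & t>0,\ x\in\R^d,\\
 u(0,\cdot)=\mu,
 \end{cases}
\end{equation}
in dimensions $d\ge2$. The noise is $\dot W=\varphi*\dot\xi$. Here $\dot\xi$ is a space-time white
noise, the convolution is in space, and $\varphi\ge0$ is smooth, even, of integral one and supported
in the ball of radius $1/2$. The spatial covariance $f=\varphi*\varphi$ therefore vanishes outside
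the unit ball, and $\int f=1$. This last condition is a normalization, since a constant can be moved
into $b$.

The function $b:\R\to\R$ is Lipschitz with constant $L_b$. Every zero of $b$ is a constant
stationary solution, so the existence of an invariant measure is in question only when $b$ has no
zero. We assume throughout that $b>0$. Solutions are taken in the It\^o--Walsh mild sense,
\[
 u(t,x)=(G_t*\mu)(x)+\int_0^t\!\int_{\R^d}G_{t-s}(x-y)\,b(u(s,y))\,W(\ud s,\ud y),
 \qquad G_t(x)=\frac{e^{-|x|^2/2t}}{(2\pi t)^{d/2}}.
\]

We ask when \eqref{E:SHE} has an invariant measure, and when it has only one. The difficulty is that
the equation has no drift and the Laplacian has no spectral gap, so there is no visible restoring
force. Tessitore and Zabczyk~\cite{TZ} and Chen and Eisenberg~\cite{CE} constructed invariant
measures by bounding second moments uniformly in time. The hypotheses of~\cite{CE} include
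\begin{equation}\label{E:weak}
 \Upsilon(0)\coloneqq(2\pi)^{-d}\int_{\R^d}\frac{\widehat f(\zeta)}{|\zeta|^2}\,\ud\zeta<\infty
 \qquad\text{and}\qquad 128\,L_b^2\,\Upsilon(0)<1,
\end{equation}
and the first of these forces $d\ge3$. Convergence to equilibrium for weak noise was proved by Gu and
Li~\cite{GL} and by Chen, Ouyang, Tindel and Xia~\cite{COTX}. Joseph, Khoshnevisan, Kim and
Mueller~\cite{JKKM} then classified the annealed ergodic invariant measures in the $L^2$ regime:
there is one for each value of the mean. The weak-noise theory thus never gives uniqueness, and it
does not apply in the plane.

Outside this regime, the closest work is that of Dunlap and Mukherjee~\cite{DM}. They study the
linear equation driven by a multiplicative noise and an independent additive noise. They construct
invariant measures for all values of the parameters, and show that the marginals are Cauchy when the
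multiplicative noise is strong. Their argument rests on the linear structure of that model.

We develop an ergodic theory of the nonlinear equation for strong noise. What matters turns out to
be the growth of $b$ at infinity, and fast growth \emph{helps}. In the plane we find the exact
growth rate that is needed. Above that rate, and for large linear growth in higher dimensions, the
system is uniquely ergodic.

\subsection{Main results}

Let $D_r(x)$ be the ball of radius $r$ around $x$, and $D_r=D_r(0)$.

\begin{definition}
A probability measure $\nu$ on locally integrable functions has a \emph{moment of order} $\gamma>0$
if
\[
 \sup_{x\in\R^d}\int\Big(\int_{D_1(x)}|h(y)|\,\ud y\Big)^\gamma\nu(\ud h)<\infty .
\]
It has a \emph{fractional moment} if this holds for some $\gamma>0$. It is \emph{homogeneous} if it
is invariant under translations of $\R^d$.
\end{definition}

An invariant measure with a fractional moment is carried by continuous functions that belong to the
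weighted spaces $L^2_\rho(\R^d)$ of~\cite{TZ,CE}, for $\rho(x)=e^{-a|x|}$ and every $a>0$; see
\eqref{E:mom}.

Let $u_\lambda$ be the \emph{parabolic Anderson model}, that is, the solution of \eqref{E:SHE} with
coefficient $\lambda z$ and $\mu\equiv1$. Its \emph{very strong disorder threshold} is
\[
 \lambda_c\coloneqq\inf\Big\{\lambda>0:\ \limsup_{t\to\infty}t^{-1}\,\E\log u_\lambda(t,0)<0\Big\}.
\]
It is finite, by the upper bound on the Lyapunov exponent in~\cite{CM}. We work under one of two
conditions:
\begin{enumerate}
 \item[(A)] $d=2$, and the limit
 $\displaystyle\kappa\coloneqq\lim_{|z|\to\infty}\frac{b(z)^2\log|z|}{z^2}$ exists in $(0,\infty]$;
 \item[(B)] $d\ge3$, and $\displaystyle\liminf_{|z|\to\infty}\frac{b(z)}{|z|}>\lambda_c$.
\end{enumerate}
Neither condition restricts $L_b$, the derivative of $b$, or the values of $b$ on bounded sets.

\begin{theorem}\label{T:plane}
Assume {\rm(A)}. Then \eqref{E:SHE} has an invariant measure with a fractional moment if and only if
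\[
 \kappa>4\pi .
\]
In that case there is a homogeneous invariant measure with moments of all orders
$\gamma<1-4\pi/\kappa$. If $\kappa<\infty$, no invariant measure has a moment of order
$\gamma>1-4\pi/\kappa$.
\end{theorem}

The proof is completed in Section~\ref{S:plane}.

\begin{theorem}\label{T:ergodic}
Assume {\rm(A)} with $\kappa>4\pi$, or assume {\rm(B)}.
\begin{enumerate}[(a)]
 \item There is exactly one homogeneous invariant measure $\nu$ with a fractional moment. It is the
 law of $U(t,\cdot)$, where $U$ is a stationary solution that is a function of the past of the
 noise. Under {\rm(B)}, $\nu$ has moments of all orders $\gamma<1$.
 \item Let $\mu$ be a signed measure with $\sup_x|\mu|(D_1(x))<\infty$, and let $u$ solve
 \eqref{E:SHE} with the same noise as $U$. Then for $\rho(x)=e^{-a|x|}$ and every $a>0$,
 \[
  \|u(t,\cdot)-U(t,\cdot)\|_{L^2_\rho}\longrightarrow0\quad\text{in probability as }t\to\infty .
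 \]
 In particular, the law of $u(t,\cdot)$ converges weakly to $\nu$.
\end{enumerate}
\end{theorem}

The proof is completed in Section~\ref{S:unique}. Part (b) applies to constants, so the system
forgets the initial mean, although $\E u(t,x)$ is conserved.

The number $4\pi$ can be guessed as follows. Where $|u|$ is of order $z$, the equation resembles the
parabolic Anderson model with $\lambda^2=\kappa/\log z$. In the plane such a coupling is first felt
after a time
\[
 T(z)=e^{4\pi/\lambda^2}=z^{4\pi/\kappa};
\]
see~\cite{BC,CSZ}, and~\cite{DG} for nonlinear equations. After that time, the mass of a region at
height $z$ has typically disappeared, while its expectation has moved to higher and rarer peaks.
Near height zero, the noise creates positive and negative mass at a rate of order one. In a steady
state, the mass per unit area at height $z$ should therefore be $T(z)$, and it should cover a
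fraction $T(z)/z$ of the plane. This is possible when $\kappa>4\pi$, and it predicts the exponent
$1-4\pi/\kappa$.

\subsection{Outline and notation}

Section~\ref{S:prelim} collects comparison tools. Section~\ref{S:QV} proves the estimate on which
the rest is built: a large mass generates quadratic variation faster than diffusion can spread it.
For linear $b$ this is close in content to the sharp free energy bound of Berger and
Lacoin~\cite{BL}. Our proof uses a moment of order $p<2$, and it tolerates a coupling that depends on
the solution. In Section~\ref{S:tight} we deduce tightness and construct $U$.
Section~\ref{S:plane} shows that the threshold and the exponent are sharp. Section~\ref{S:unique}
proves uniqueness, and Section~\ref{S:disc} contains examples and open questions.

Several ingredients are borrowed. Stochastic calculus as a route to strong disorder goes back to
Carmona and Hu~\cite{CH}; see also~\cite{JL}. The interpolation in Section~\ref{SS:linear} is in the
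style of~\cite{Ka,CFG}. Monotone pullback limits are standard~\cite{Chu}. The reduction of uniqueness
to ordered pairs is familiar from interacting diffusions~\cite{CG}. The bookkeeping in
Lemma~\ref{L:escape} is a form of size-biasing~\cite{Bi}.

We write $u_t=u(t,\cdot)$, $\ip{g,h}=\int gh$, $\widetilde h=\varphi*h$ and $\chi_R=\chi(\cdot/R)$.
The norm of $L^q(\Omega)$ is $\|\cdot\|_q$, and $[N]$ is the quadratic variation of $N$. Constants
$c,C$ never depend on the scale $R$. For $R\ge1$ we use the weights
\[
 \rho_R(x)=\exp\Big(-\sqrt{1+|x|^2/R^2}\Big).
\]
They increase with $R$, and satisfy $|\nabla\rho_R|\le\rho_R/R$, $|\Delta\rho_R|\le C\rho_R/R^2$ and
$G_t*\rho_R\le C\rho_R$ for $t\le R^2$. A Brownian motion started at $x$ visits $D_{2R}$ before time
$R^2$ with probability at most $C\rho_R(x)$.

The noise is defined for all $t\in\R$, relative to a filtration $(\F_t)$. Random initial conditions
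at time $s$ are $\F_s$-measurable, and estimates for deterministic data are applied conditionally.
An adapted field is \emph{stationary}, or \emph{homogeneous}, if its joint law with the noise and the
other fields under discussion is invariant under translations of time, or of space. Finally, we set
\begin{equation}\label{E:astar}
 \alpha_*=2+\frac{\kappa}{2\pi}\quad\text{under (A)},\qquad \alpha_*=\infty\quad\text{under (B)}.
\end{equation}
Thus the hypothesis of Theorem~\ref{T:ergodic} says that $\alpha_*>d+2$.

\section{Comparison tools}\label{S:prelim}

We recall from~\cite[Theorems 1.2, 1.7 and 1.8]{ChH} that if $\int e^{-a|x|^2}|\mu|(\ud x)<\infty$
for all $a>0$, then \eqref{E:SHE} has a unique solution. It is continuous for $t>0$, and
\begin{equation}\label{E:mom}
 \|u(t,x)\|_q\le C_q\big(1+(G_t*|\mu|)(x)\big),\qquad 0<t\le1,\quad q\ge2 .
\end{equation}

For a bounded predictable field $a$ and a continuous path $B$, let
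\[
 \cE^a_{s,t}(B)=\exp\Big(\int_s^ta(r,B_r)\,W(\ud r,B_r)-\frac{f(0)}2\int_s^ta(r,B_r)^2\,\ud r\Big).
\]
This is a martingale in $t$ with mean one. Its moments of each real order are bounded for
$t-s\le1$. Since $f$ vanishes outside $D_1$, for $s,s'\le t$ we have
\begin{equation}\label{E:orth}
 \E\big[\cE^a_{s,t}(B)\,\cE^{a'}_{s',t}(B')\big]=1\qquad\text{if }|B-B'|\ge1\text{ on }[s\vee s',t].
\end{equation}
Let $\mathbf E_{s,x}$ be the expectation for an independent Brownian motion started from $x$ at time
$s$.

\begin{lemma}\label{L:FK}
The solution of $\ud Y=(\frac12\Delta Y+g)\,\ud t+aY\,\ud W$, with a predictable source $g$, is given
by
\[
 \ip{Y_t,\phi}=\int Y_0(x)\,\mathbf E_{0,x}\big[\cE^a_{0,t}(B)\phi(B_t)\big]\ud x
 +\int_0^t\!\!\int g(s,x)\,\mathbf E_{s,x}\big[\cE^a_{s,t}(B)\phi(B_t)\big]\ud x\,\ud s .
\]
\end{lemma}
\begin{proof}
Apply It\^o's formula to $\cE^a_{s,t}(B)\phi(B_t)$ and average over $B$. This shows that the right
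side solves the equation. Uniqueness follows from Gronwall's lemma.
\end{proof}

The difference of two solutions $u,u'$ of \eqref{E:SHE} solves such an equation, with $g=0$ and
$|a|\le L_b$. Hence solutions preserve order, and
\begin{gather}
 \E\big[(u_t-u'_t)_+\,\big|\,\F_s\big]\le G_{t-s}*(u_s-u'_s)_+,\label{E:L1}\\
 \E\big[(u_{s+1}-u'_{s+1})^2\,\big|\,\F_s\big]\le C\,\big(G_1*|u_s-u'_s|\big)^2 .\label{E:L2}
\end{gather}

Next we dominate the positive part of $u$ by a nonnegative solution with a constant source.

\begin{lemma}\label{L:dom}
Assume {\rm(A)} or {\rm(B)}. There are a constant $J_0$, an increasing convex bijection
$\psi:\R\to(0,\infty)$, and a Lipschitz function $\sigma$ with $\sigma(0)=0$ and $\sigma>0$ on
$(0,\infty)$, with the following properties.
\begin{enumerate}[(i)]
 \item If $J\ge J_0$, $V_0\ge\psi(u_0)$, and
 \begin{equation}\label{E:V}
  \ud V=\big(\tfrac12\Delta V+J\big)\ud t+\sigma(V)\,\ud W,
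 \end{equation}
 then $V_t\ge\psi(u_t)$ for all $t$.
 \item We have $\psi(z)\le C(1+|z|)$, $\ z\le C(1+\psi(z))$, and $|\psi^{-1}(v)|\le C(v+1/v)$.
 \item Under {\rm(A)}, $\sigma(v)^2v^{-2}\log v\to\kappa$ as $v\to\infty$, and $\sigma$ is linear near
 zero. Under {\rm(B)}, $\inf_{v>0}\sigma(v)/v>\lambda_c$.
\end{enumerate}
\end{lemma}
\begin{proof}
Take $z_1=1$ under (A). Under (B), choose $z_1>0$ with $\inf_{z\ge z_1}b(z)/z>\lambda_c$. Let
$c_0=L_b\vee(b(z_1)/z_1)$ and
\[
 \psi(z)=\exp\Big(-c_0\int_z^{z_1}\frac{\ud s}{b(s)}\Big)\quad(z\le z_1),\qquad
 \psi(z)=1+\frac{c_0(z-z_1)}{b(z_1)}\quad(z\ge z_1).
\]
Then $\psi$ is $C^1$. For almost every $z<z_1$ we have $\psi''b^2=c_0(c_0-b')\psi\in[0,2c_0^2]$.
Define $\sigma$ by $\sigma\circ\psi=\psi'b$. It is Lipschitz, and $\sigma(v)=c_0v$ for $v\le1$. For
$v=\psi(z)\ge1$,
\[
 \frac{\sigma(v)}v=\frac{b(z)}{z-z_1+b(z_1)/c_0}\ge\frac{b(z)}z .
\]
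This gives (iii). The bound $b(s)\le b(z_1)+c_0|s-z_1|$ gives (ii).

Because $f$ is smooth, $u$ has a locally square integrable gradient for $t>0$. It\^o's formula,
applied to mollifications of $\psi$, shows that $\psi(u)$ solves \eqref{E:V} with $J$ replaced by
\[
 \tfrac12\psi''(u)\big(f(0)b(u)^2-|\nabla u|^2\big)\le J_0\coloneqq c_0^2f(0).
\]
So $V-\psi(u)$ solves a linear equation with a nonnegative source, and (i) follows.
\end{proof}

The field $-u$ solves \eqref{E:SHE} with coefficient $b(-\,\cdot)$ and noise $-W$, so the lemma
applies to it too. We mark the two sets of objects with $+$ and $-$. When
$V_0^\pm=\psi^\pm(\pm u_0)$,
\begin{equation}\label{E:Vpm}
 |u|\le C(1+V^++V^-).
\end{equation}
By Lemma~\ref{L:FK} with $a=\sigma(V)/V$, the field $V$ satisfies \eqref{E:mom}. For $t\le R^2$ and a
suitable $C$, the process $e^{-Ct/R^2}\ip{V_t,\rho_R}+CR^d(R^2-t)$ is a nonnegative supermartingale.
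Hence, for $Y=V$ and, by \eqref{E:Vpm}, also for $Y=u$,
\begin{equation}\label{E:max}
 \P\Big(\sup_{t\le R^2}\ip{|Y_t|,\rho_R}\ge\Lambda\Big)\le
 \frac{C}{\Lambda}\big(\ip{|Y_0|,\rho_R}+R^{d+2}\big).
\end{equation}

\section{A lower bound on the quadratic variation}\label{S:QV}

In this section $Y$ stands for $u$, with $S=b(u)$ and $J=0$, or for $V$, with $S=\sigma(V)$. Set
\[
 Q_R[s,t]=\int_s^t\!\int_{D_{6R}}\widetilde S(r,x)^2\,\ud x\,\ud r .
\]
The martingale $\int\!\!\int\zeta S\,\ud W$ has quadratic variation
$\int\|\varphi*(\zeta S_r)\|_{L^2}^2\,\ud r$. Since $S\ge0$, this is at most $CQ_R$ if
$|\zeta|\le C\one_{D_{5R}}$, and it is at least $cQ_R$ if $\zeta=\rho_R$.

\begin{proposition}\label{P:QV}
Assume {\rm(A)}, or assume {\rm(B)} and $Y=V$. Let $2<\alpha<\alpha_*$. There are $\beta,\delta>0$
such that the following holds for all $A>0$, all $\chi\in C_c^\infty(D_2)$ and all large $R$. If
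\begin{equation}\label{E:hyp}
 R^{d-\delta}(1+JR^2)\le M\le R^\alpha,\qquad|\ip{Y_0,\chi_R}|\ge M,\qquad
 \ip{|Y_0|,\rho_R}\le R^A,
\end{equation}
then, with $t_1=R^{2-\beta}$,
\begin{equation}\label{E:QV}
 \E\big[Q_R[0,t_1]\wedge M^2\big]\ge M^2\,R^{\delta}\,\frac{t_1}{R^2}.
\end{equation}
\end{proposition}

Diffusion changes a mass $M$ at scale $R$ at the relative rate $R^{-2}$. The proposition says that
the noise acts faster, by a factor $R^\delta$. It is often used in the following form.

\begin{corollary}\label{C:occ}
Let $\tau\le\tau'$ be bounded stopping times, and suppose that $Y_t$ satisfies \eqref{E:hyp} for all
$t\in[\tau,\tau')$. Then
\[
 \E[\tau'-\tau\mid\F_\tau]\le R^{2-\delta}\big(1+M^{-2}\,\E[Q_R[\tau,\tau']\mid\F_\tau]\big).
\]
The same holds with $Q_R=Q_R^++Q_R^-$ if at each such time one of $V^\pm_t$ satisfies \eqref{E:hyp}.
\end{corollary}
\begin{proof}
Apply \eqref{E:QV} on each interval $[\tau+jt_1,\tau+(j+1)t_1]$ that starts before $\tau'$. There are
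at least $(\tau'-\tau)/t_1$ of them. The sum of $Q_R\wedge M^2$ over these intervals is at most
$Q_R[\tau,\tau']+M^2$.
\end{proof}

\subsection{The planar case}

Assume (A). For each $\kappa'<\kappa$ there is $y_0>1$ such that
\begin{equation}\label{E:Slow}
 S\ge\sqrt{\kappa'}\,|Y|\big/\sqrt{\log(y_0+|Y|)} .
\end{equation}
We first dispose of very high values.

\begin{lemma}\label{L:spike}
Let $\tau\le R^2$ be a stopping time such that $\ip{|Y_t|,\rho_R}\le R^A$ for $t<\tau$. Then
\begin{equation}\label{E:far}
 \big\|Y(t,x)\one_{\{t<\tau\}}\big\|_q\le C_qR^A/\rho_R(x),\qquad t\ge1 .
\end{equation}
Moreover, for large $R$ we have $|Y|\le C\sqrt{\log R}\;S+\mathcal R$, where $\mathcal R\ge0$
satisfies
\[
 \E\int_0^\tau\!\!\int_{D_{7R}}\mathcal R\le R^{-10},\qquad
 \E\big[\mathcal R(t,x)^2;\,t<\tau\big]\le R^{-10}\quad(t\ge1,\ x\in D_{7R}).
\]
\end{lemma}
\begin{proof}
The bound \eqref{E:far} is \eqref{E:mom} applied from time $t-1$. Let
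$\mathcal R=|Y|\one\{|Y|>R^k\}$, where $k=k(A)$ is large. The pointwise inequality follows from
\eqref{E:Slow}. The estimates for $t\ge1$ follow from \eqref{E:far} with $q=4$. For $t\le1$ we use
$\mathcal R\le R^{-k/2}|Y|^{3/2}$. On $\{\tau>0\}$, \eqref{E:mom} gives
$\E\int_{D_{7R}}|Y_t|^{3/2}\le C(R^2+R^{3A/2}t^{-1/2})$, which is integrable in $t$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:QV} under {\rm(A)}]
We may assume that $A\ge4$. Choose $\kappa'<\kappa$, $p\in(1,2)$ and $\eps\in(0,1)$ such that
\begin{equation}\label{E:choice}
 \frac{p(p-1)}2\cdot\frac{\kappa'(2-\eps)}{4\pi(\alpha-2+\eps)}>1 .
\end{equation}
Set $\beta=\eps/2$, $\delta=\eps(2-p)/100$, and
\[
 t_0=R^{2-\eps},\qquad z=\frac M{R^2},\qquad z'=R^{\alpha-2+\eps},\qquad
 \lambda^2=\frac{\kappa'}{\log(y_0+z')} .
\]
Then $R^{-\delta}\le z\le R^{-\eps}z'$ and $Jt_1\le zR^{\delta-\eps/2}$. Also $S\ge\lambda|Y|$
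wherever $|Y|\le z'$.

Suppose that \eqref{E:QV} fails. Let $\tau$ be the first time at which $Q_R[0,t]\ge M^2$, or
$\ip{|Y_t|,\rho_R}\ge R^{A+1}$, or $t=R^2$. Using \eqref{E:max}, we get
\begin{equation}\label{E:small}
 \E\,Q_R[0,t_1\wedge\tau]\le z^2R^\delta\,R^2t_1,\qquad\P(\tau\le t_1)\le R^{-\eps/4}.
\end{equation}
Write $I=\one_{\{t<\tau\}}$. For $j=1,2$, let $\mathcal C_j=[jt_0,t_1]\times D_{(6-j)R}$ and
\[
 \|F\|_{q,j}^q=\frac1{R^2t_1}\int_{\mathcal C_j}\E|F|^q .
\]
We will convolve with heat kernels at times at most $t_0$. By \eqref{E:far}, the contribution of
points at distance more than $R/2$ is then smaller than every power of $R$, and we omit it.

\medskip\noindent\textbf{Step 1: second moments.}
By Lemma~\ref{L:spike}, $\varphi*|Y|\le C\sqrt{\log R}\,\widetilde S+\widetilde{\mathcal R}$. Apply
\eqref{E:mom} from time $t-1$, and use $G_1\le C\,G_2*\varphi$ and \eqref{E:small}. This gives
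\begin{equation}\label{E:Y2}
 \|YI\|_{2,1}\le C\big(1+\sqrt{\log R}\;zR^{\delta/2}\big)\le zR^{2\delta}.
\end{equation}
For $(t,x)\in\mathcal C_2$, put $k_r=G_r*\varphi$ and
\[
 X_s=(k_{t-s}*Y_s)(x)+J(t-s)\quad(t-t_0\le s\le t),\qquad
 N(t,x)=X_{t\wedge\tau}\,\one_{\{\tau>t-t_0\}} .
\]
The process $X$ is a martingale, with
\[
 \ud[X]_s=\|\varphi*(k_{t-s}(x-\cdot)S_s)\|_{L^2}^2\,\ud s .
\]
On $\{t<\tau\}$ we have $N=\widetilde Y$. The density of $[X]$ is at most
$\int k_{t-s}(x-y)^2S(s,y)^2\,\ud y$. Moreover $S\le C(1+|Y|)$ and
$\int_0^{t_0}\|k_r\|_{L^2}^2\,\ud r\le C\log R$. So \eqref{E:Y2} yields $\|N\|_{2,2}\le zR^{3\delta}$.

Call a subset of $\Omega\times\mathcal C_j$ \emph{small} if its measure is at most
$CR^{-\eps/4}R^2t_1$. By H\"older's inequality and the choice of $\delta$,
\begin{equation}\label{E:smallset}
 \|F\one_H\|_{p,j}\le zR^{-\delta}\qquad\text{if }\|F\|_{2,j}\le CzR^{3\delta}\text{ and $H$ is small.}
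\end{equation}
The set $\{\tau\le t_1\}$ is small by \eqref{E:small}, and $\{|Y|I>z'\}$ is small by \eqref{E:Y2}.
Let $\mathcal C'$ be the set of $(s,y)\in\mathcal C_2$ such that
$[s,s+t_0]\times D_{\sqrt{t_0}\log R}(y)\subset\mathcal C_2$. Then
$\Omega\times(\mathcal C_2\setminus\mathcal C')$ is small too.

\medskip\noindent\textbf{Step 2: the moment of order $p$.}
Define
\[
 K(r,y)=G_r(y)^2\,\one\{\log^4R\le r\le t_0,\ |y|\le\sqrt r\log R\}.
\]
Its total mass is $|K|=(1+o(1))(2-\eps)(\log R)/(4\pi)$. On the support of $K$ we have
$k_r(y')\ge(1-o(1))G_r(y)$ whenever $|y'-y|\le1/2$. Since $S\ge0$, the density of $[X]$ at time $t-r$
is at least $(1-o(1))\int K(r,y)\widetilde S(t-r,x+y)^2\,\ud y$. Apply It\^o's formula to smooth
approximations of $|\cdot|^p$ and use Fatou's lemma. With $c_p=(1-o(1))\,p(p-1)/2$, we get
\[
 \E|N(t,x)|^p\ge c_p\iint K(r,y)\,
 \E\big[|X_{t-r}|^{p-2}\,\widetilde S(t-r,x+y)^2;\ t-r<\tau\big]\,\ud r\,\ud y .
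\]
Let $\pi$ be the measure $(R^2t_1|K|)^{-1}K(r,y)\,\ud r\,\ud y\,\ud t\,\ud x\,\ud\P$, restricted to
$(t,x)\in\mathcal C_2$ and $t-r<\tau$. Then
\[
 c_p|K|\int|X|^{p-2}\widetilde S^2\,\ud\pi\le\|N\|_{p,2}^p,\qquad
 \int|X|^p\,\ud\pi\le\|N\|_{p,2}^p,\qquad
 \int\widetilde S^p\,\ud\pi\ge\|\widetilde SI\one_{\mathcal C'}\|_{p,2}^p .
\]
The middle inequality is Jensen's inequality for the stopped martingale. Now write
$\widetilde S^p=(|X|^{p-2}\widetilde S^2)^{p/2}(|X|^p)^{1-p/2}$ and use H\"older's inequality. We
obtain
\begin{equation}\label{E:key}
 \|N\|_{p,2}\ge\sqrt{c_p|K|}\;\|\widetilde SI\one_{\mathcal C'}\|_{p,2}.
\end{equation}
We have $\widetilde S\ge\lambda\big(|\widetilde Y|-\varphi*(|Y|\one_{\{|Y|>z'\}})\big)$. Therefore
\eqref{E:smallset} turns \eqref{E:key} into
\[
 \|\widetilde YI\|_{p,2}+zR^{-\delta}\ge\lambda\sqrt{c_p|K|}\,
 \big(\|\widetilde YI\|_{p,2}-2zR^{-\delta}\big).
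\]
By \eqref{E:choice}, $\lambda\sqrt{c_p|K|}$ converges to a number larger than one. Hence
\begin{equation}\label{E:contra}
 \|\widetilde YI\|_{p,2}\le CzR^{-\delta}.
\end{equation}

\medskip\noindent\textbf{Step 3: the initial mass is still present.}
For $t\le t_1$, the weak form of the equation, \eqref{E:small} and Lemma~\ref{L:spike} give
\[
 \E\big|\ip{Y_{t\wedge\tau}-Y_0,\chi_R}\big|\le C\big(\E Q_R[0,t_1\wedge\tau]\big)^{1/2}
 +\frac C{R^2}\,\E\int_0^{t_1\wedge\tau}\!\!\!\int_{D_{2R}}|Y|+CJt_1R^2=o(M).
\]
So with probability at least $1/2$ we have $t<\tau$ and $|\ip{Y_t,\chi_R}|\ge M/2$. Also
$|\ip{Y_t-\widetilde Y_t,\chi_R}|\le CR^{-1}\int_{D_{3R}}|Y_t|$, whose average on $\{t<\tau\}$ is
$o(M)$ by \eqref{E:Y2}. It follows that $\|\widetilde YI\|_{1,2}\ge cz$. This contradicts
\eqref{E:contra}.
\end{proof}

\subsection{The case of linear growth}\label{SS:linear}

\begin{proof}[Proof of Proposition~\ref{P:QV} under {\rm(B)}]
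Let $a=\sigma(V)/V$. Choose $\lambda\le\inf_{v>0}\sigma(v)/v$ such that
$\E\log u_\lambda(t,0)\le-ct$ for large $t$. Put $Z_t=\int_{D_1}u_\lambda(t,x)\,\ud x$. Jensen's
inequality in Lemma~\ref{L:FK} gives $\E\log Z_t\le\E\log u_\lambda(t+1,0)+C$. As a function of the
white noise, $\log Z_t$ is Lipschitz with constant $\lambda\sqrt{f(0)t}$. Gaussian concentration
gives $\P(Z_t>e^{-ct/2})\le e^{-c't}$. Since $\E Z_t$ is constant, the Cauchy--Schwarz inequality
shows that $\E\sqrt{Z_t}\le Ce^{-c''t}$.

Choose $0\le v\le V_0\one_{D_{2R}}$ with total mass $M'=cM$. For $0\le s\le t$, let
\[
 \Xi_s=\int v(x)\,\mathbf E_{0,x}\big[\cE^a_{0,s}(B)\,\widehat\cE^{\,\lambda}_{s,t}(B)\big]\ud x,
\]
where $\widehat\cE$ is built from an independent copy of the noise. Use It\^o's formula, forward in
time for $\cE$ and backward in time for $\widehat\cE$. It expresses
$\frac{\ud}{\ud s}\E\sqrt{\eps+\Xi_s}$ as an integral of
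\[
 -\tfrac18(\eps+\Xi_s)^{-3/2}\big(a(s,B_s)a(s,B'_s)-\lambda^2\big)f(B_s-B_s')\le0
\]
against a positive measure on $\Omega$ and pairs of paths. By time reversal, $\Xi_0$ has the law of
$\ip{v,u_\lambda(t)}$. Condition on $\F_{t-1}$, and use $G_1*v\le CM\rho_R$ and the subadditivity of
the square root. We get
\begin{equation}\label{E:decay}
 \E\sqrt{\Xi_t}\le\E\sqrt{\Xi_0}\le\E\sqrt{\ip{G_1*v,u_\lambda(t-1)}}\le C\sqrt M\,R^de^{-c''t}.
\end{equation}

Take $\beta=1$ and $\delta=1/2$, so that $t_1=R$. Consider
$\int v(x)\,\mathbf E_{0,x}[\cE^a_{0,t}(B)]\,\ud x$ with each path stopped when it leaves $D_{5R}$.
This is a martingale of the form $M'+N_t$. The paths that have not been stopped carry a density
bounded by $V$, so $[N]_t\le Q_R[0,t]$. The paths stopped before time $t_1$ have expected weight
$o(M)$. By \eqref{E:decay}, $M'+N_{t_1}=o(M)$ in probability. Since
\[
 \P\big(|N_{t_1}|\ge M'/2\big)\le CM^{-2}\,\E\big[[N]_{t_1}\wedge M^2\big],
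\]
the left side of \eqref{E:QV} is at least $cM^2$. This is more than we need.
\end{proof}

\section{Tightness and construction}\label{S:tight}

In this section $\alpha_*>d+2$. For a homogeneous random field $h$, define the \emph{growth index}
\[
 \iota(h)=\inf\Big\{\alpha>0:\ \exists\,\eps>0\text{ with }
 \P\Big(\int_{D_R}|h|>R^\alpha\Big)\le R^{-\eps}\text{ for all large }R\Big\}.
\]
Summing over dyadic balls shows that $\int_{D_R}|h|$ may be replaced by $\ip{|h|,\rho_R}$ in this
definition. A moment of order $\gamma\le1$ implies $\iota(h)\le d/\gamma$. We write
$\Av[F]=T^{-1}\int_0^T\E F_t\,\ud t$.

\begin{proposition}\label{P:tight}
Let $V$ solve \eqref{E:V} from a homogeneous initial condition $V_0\ge0$. Suppose that
$\iota_0\coloneqq\max\{d+2,\iota(V_0)\}<\alpha<\alpha_*$. Then for every $\eps>0$ and all large $R$,
\begin{equation}\label{E:tight}
 \limsup_{T\to\infty}\ \Av\big[\ip{V,\rho_R}\wedge R^\alpha\big]\le CR^{\iota_0+\eps}.
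\end{equation}
\end{proposition}
\begin{proof}
Let $m=\ip{V,\rho_R}$, $M=R^\alpha$ and $a_T(R)=\Av[\one\{m\ge M\}]$. It suffices to show that, for
each $\alpha\in(\iota_0,\alpha_*)$ and each small $\eps>0$,
\begin{equation}\label{E:aT}
 \limsup_{T\to\infty}a_T(R)\le CR^{d+2-\alpha+\eps}.
\end{equation}
Indeed, \eqref{E:tight} follows by applying \eqref{E:aT} at the points of a partition of
$[\iota_0+\eps,\alpha]$ with mesh at most $\eps$.

Take $\delta$ from Proposition~\ref{P:QV}, and let $\eta=\delta/(4\alpha)$. Put
\[
 R^+=R^{1+\eta},\qquad M^+=M^{1+\eta},\qquad\Lambda=4M^+,\qquad m^+=\ip{V,\rho_{R^+}}\ge m,\qquad
 q=\int_{D_R}V .
\]
Let $T\ge R^2$, and let $N$ be the martingale part of $m$.

\medskip\noindent\textbf{Step 1: an upper bound on $[N]$.}
Let $\Phi(m)=\int_0^m(\Lambda-y)_+\,\ud y$. Regard $m$ as a homogeneous field by translating the
weight. It solves $\ud m=(\frac12\Delta m+J\int\rho_R)\,\ud t+\ud N$, and $|\nabla m|\le m/R$.
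Integration by parts under the expectation gives
\[
 \E[\Phi'(m)\Delta m]=\E\big[|\nabla m|^2;\,m\le\Lambda\big]\le R^{-2}\,\E[m^2\wedge\Lambda^2].
\]
Since $0\le\Phi\le\Lambda^2$, It\^o's formula yields
\begin{equation}\label{E:upN}
 \frac1T\,\E\int_0^{T+t_1}\one_{\{m\le\Lambda\}}\,\ud[N]\le
 C\Big(\frac{\Lambda^2}T+\frac{\Av[m^2\wedge\Lambda^2]}{R^2}+\Lambda R^d\Big).
\end{equation}

\medskip\noindent\textbf{Step 2: a lower bound on $[N]$.}
Condition on $\F_t$, and suppose that $m_t^+\le M^+$ and $q_t\ge R^{d+2}$. Let $\tau$ be the first
time after $t$ at which $m=\Lambda$. If $\tau\le t+t_1$, then $N_\tau-N_t\ge\Lambda/2$, because the
drift of $m$ over this interval is $o(\Lambda)$. So the expected increment of $[N]$ on
$[t,\tau\wedge(t+t_1)]$ is at least $\Lambda^2\,\P(\tau\le t+t_1\mid\F_t)/4$. Recall also that
$\ud[N]\ge c\,\ud Q_R$. Proposition~\ref{P:QV}, with $q_t\wedge M$ in place of $M$ and
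$\chi\ge\one_{D_1}$, now gives
\[
 \E\Big[\int_t^{t+t_1}\one_{\{m\le\Lambda\}}\,\ud[N]\ \Big|\ \F_t\Big]\ge
 c\,\E\big[Q_R[t,t+t_1]\wedge M^2\mid\F_t\big]\ge c\,(q_t\wedge M)^2R^{\delta-2}t_1 .
\]
Integrate over $t\in[0,T]$ and compare with \eqref{E:upN}. With $X=\Av[q^2\wedge M^2]$, we find
\begin{equation}\label{E:X}
 R^\delta\big(X-M^2a_T(R^+)-R^{2d+4}\big)\le
 C\Big(\frac{\Lambda^2R^2}T+M^{2\eta}\,\Av[m^2\wedge M^2]+\Lambda R^{d+2}\Big).
\end{equation}

\medskip\noindent\textbf{Step 3: iteration.}
On $\{m^+\le M^+\}$, the points outside $D_{R\log^2R}$ contribute at most $1$ to $m$. Cover that ball
by balls of radius $R$ and use homogeneity. This gives
\[
 M^2a_T(R)\le\Av[m^2\wedge M^2]\le(\log R)^C(X+1)+M^2a_T(R^+).
\]
Insert the second inequality into \eqref{E:X}. Since $M^{2\eta}=R^{\delta/2}$, the multiple of $X$ on
the right can be absorbed. We obtain
\[
 a_T(R)\le(\log R)^C\Big(a_T(R^+)+R^{d+2-\alpha}+\frac{R^{2-\delta/2}}T\Big).
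\]
Iterate along $R_n=R^{(1+\eta)^n}$, and stop at the first $n$ with $R_n^2>T$. The product of the
logarithmic factors up to index $i$ is at most $C_\eps R_i^\eps$. The terms $R_i^{d+2-\alpha}$
contribute at most the right side of \eqref{E:aT}. The terms containing $1/T$ contribute
$O(T^{\eps/2-\delta/4})$. Finally, \eqref{E:max} and $\alpha>\iota_0$ give
$a_T(R_n)\le R_n^{-\eps_0}$ for some $\eps_0>0$. For $\eps<\eps_0$, the last remainder therefore tends
to zero as $T\to\infty$.
\end{proof}

\begin{lemma}\label{L:index}
Let $h$ be homogeneous and $d+2\le\iota_0<\alpha_*$. Suppose that
$\E[(\int_{D_R}|h|)\wedge R^\alpha]\le C_{\alpha,\eps}R^{\iota_0+\eps}$ for all
$\alpha\in(\iota_0,\alpha_*)$, all $\eps>0$ and all large $R$. Then $\iota(h)<\iota_0$. If
$\iota_0=d+2$, then the law of $h$ has moments of all orders $\gamma<1-2/(\alpha_*-d)$.
\end{lemma}
\begin{proof}
Let $r=R^{1+c}$, where $c>0$ and $(1+c)\iota_0<\alpha$. Cover $D_r$ by balls of radius $R$. For small
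$\eps$ and some $\eps'>0$,
\[
 \E\Big[\Big(\int_{D_r}|h|\Big)\wedge R^\alpha\Big]\le Cr^dR^{\iota_0-d+\eps}\le r^{\iota_0-2\eps'}.
\]
Markov's inequality at the level $r^{\iota_0-\eps'}$ proves the first claim. For the second, let
$y=R^{\alpha-d}$. Homogeneity and Jensen's inequality give
\[
 \E\Big[\Big(\int_{D_1}|h|\Big)\wedge y\Big]\le
 CR^{-d}\,\E\Big[\Big(\int_{D_R}|h|\Big)\wedge R^\alpha\Big]\le Cy^{(2+\eps)/(\alpha-d)} .
 \qedhere
\]
\end{proof}

We call a field \emph{moderate} if it is stationary, homogeneous, and has $\iota<d+2$. For an
adapted field $h$, let $u^{s,h}$ be the solution of \eqref{E:SHE} started from $h_s$ at time $s$. We
call $h$ a \emph{supersolution} if $u^{s,h}_t\le h_t$ for all $s\le t$. \emph{Subsolutions} are
defined by the reverse inequality.

\begin{lemma}\label{L:mono}
Let $h$ be a moderate supersolution or subsolution. As $s\to-\infty$, the field $u_t^{s,h}$ converges
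monotonically, and almost surely in every $L^1(\rho_R)$, to a moderate solution. The law of the limit
has moments of all orders $\gamma<1-2/(\alpha_*-d)$.
\end{lemma}
\begin{proof}
Monotonicity in $s$ follows from the comparison principle. The positive and negative parts of
$u_t^{s,h}$ are then monotone in $s$ as well, so the limits of their truncated expectations equal the
Ces\`aro limits. By \eqref{E:Vpm} and Proposition~\ref{P:tight}, the limit field satisfies the
hypothesis of Lemma~\ref{L:index} with $\iota_0=d+2$. In particular it lies in $L^1(\rho_R)$, and the
convergence holds in that space. It solves the equation by \eqref{E:L1}.
\end{proof}

We can now construct $U$. Start \eqref{E:V} from $0$ at time $s$, and let $s\to-\infty$. The argument
of Lemma~\ref{L:mono} produces a moderate solution $V^J$ of \eqref{E:V}. In Lemma~\ref{L:FK}, keep
only the source from the last unit of time. Jensen's inequality then gives
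\begin{equation}\label{E:neg}
 \E\big[1/V^J(t,x)\big]\le C/J,
\end{equation}
with $C$ independent of $J$. By Lemma~\ref{L:dom}, $h^J\coloneqq\psi^{-1}(V^J)$ is a moderate
supersolution for every $J\ge J_0$. We define
\begin{equation}\label{E:U}
 U\coloneqq\lim_{s\to-\infty}u^{s,h^{J_0}}.
\end{equation}
This is a moderate solution, and it is a function of the past of the noise. The law $\nu$ of $U_0$
is a homogeneous invariant measure. It has moments of all orders $\gamma<1-4\pi/\kappa$ under (A),
and of all orders $\gamma<1$ under (B).

\section{Sharpness in the plane -- Proof of Theorem~\ref{T:plane}}\label{S:plane}

In this section we assume (A) with $0<\kappa<\infty$. Let $u$ be a stationary solution whose law has
a moment of order $\gamma\in(0,1)$. We do not assume that it is homogeneous. Define
\[
 \mathcal Q(R,x)=\int_0^{R^2}\!\!\int_{D_R(x)}\big(\varphi*b(u_t)\big)^2 .
\]
We bound $\mathcal Q$ from below and from above, and then compare the two bounds.

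\subsection{The lower bound}

\begin{lemma}\label{L:lower}
For every $\vartheta<\min\{4,\alpha_*\}$,
\begin{equation}\label{E:H}
 \liminf_{R\to\infty}\ \inf_x\ \P\big(\mathcal Q(R,x)\ge R^{2\vartheta}\big)>0 .
\end{equation}
\end{lemma}
\begin{proof}
Since $\inf b>0$, \eqref{E:H} holds for $\vartheta<2$. Fix $2<\alpha<\min\{4,\alpha_*\}$, take
$\delta$ from Proposition~\ref{P:QV}, and let $\eta=\delta/40$. We show that if \eqref{E:H} holds for
some $\vartheta\in[2-\delta/2,\alpha]$, then it holds for every
\[
 \vartheta'<\frac{\vartheta+4\eta}{1+\eta}.
\]
Since $\alpha<4$, finitely many such steps reach $\alpha$, and this proves the lemma.

Put $R'=R^{1+\eta}$, $M=R^\vartheta$ and $\Lambda=(R')^{\vartheta'}$. The cylinder
$[0,R'^2]\times D_{R'}(x)$ contains $n\asymp R^{4\eta}=R^{\delta/10}$ disjoint cylinders
$[s_i,s_i+2R^2]\times D_{7R}(y_i)$. Note that $\Lambda=o(nM)$.

Suppose that $\P(\mathcal Q(R',x)\ge\Lambda^2)\to0$ along some sequence of $R$ and $x$. Let $\tau$ be
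the first time at which the integral defining $\mathcal Q(R',x)$ reaches $\Lambda^2$, or
$\ip{|u_t|,\rho_{R'}(\cdot-x)}$ reaches $R^A$, or $t=R'^2$. For large $A$, the moment assumption and
\eqref{E:max} give $\P(\tau<R'^2)\to0$.

\medskip\noindent\textbf{Step 1: many cylinders contain a large mass.}
Fix $\chi\in C_c^\infty(D_2)$ with $\chi\ge0$ and $\chi=1$ on $D_{3/2}$. By \eqref{E:H}, the
martingale $\int\!\!\int\chi_R(\cdot-y_i)\,b(u)\,\ud W$ on $[s_i,s_i+R^2]$ has quadratic variation at
least $M^2$ with probability at least $c$. A continuous martingale $N$ with $N_0=0$ satisfies
$\P([N]\ge M^2,\ \sup|N|\le\eps M)\le\eps^2$. So our martingale reaches $\eps M$ in absolute value
with probability at least $c/2$, for some fixed $\eps>0$.

On that event, the weak form of the equation provides a time $t\in[s_i,s_i+R^2]$ and a function
$\zeta_i\in\{\pm\chi_R,\pm(\Delta\chi)_R\}$, translated by $y_i$, such that
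\[
 \ip{u_t,\zeta_i}\ge2M_1,\qquad M_1\coloneqq\eps M/5 .
\]
We then call $i$ \emph{active}, and let $\tau_i$ be the first such time. With probability bounded
away from zero, at least $c'n$ indices are active.

\medskip\noindent\textbf{Step 2: each of these masses is quickly lost.}
Let $t_2=R^{2-\delta/2}$. For active $i$, let $\tau_i'$ be the first time after $\tau_i$ at which
$\ip{u_t,\zeta_i}\le M_1$, or $t=\tau_i+t_2$, or $t\ge\tau$. Corollary~\ref{C:occ} gives
$\E[\tau_i'-\tau_i;\ i\text{ active}]\le Cn^2R^{2-\delta}$. So the probability that
$\tau_i'=\tau_i+t_2$ for some $i$ is at most $Cn^3R^{-\delta/2}$, which tends to zero.

Apply Lemma~\ref{L:spike} at scale $R'$, and then the Cauchy--Schwarz inequality. With probability
tending to one, for all active $i$,
\[
 \int_{\tau_i}^{\tau_i'}|\ip{u_t,\Delta\zeta_i}|\,\ud t\le
 \frac C{R^2}\Big(\sqrt{\log R}\;(t_2R^2)^{1/2}\Lambda+1\Big)=o(M).
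\]
Therefore, with probability tending to one, every active $i$ satisfies
\[
 N_i\coloneqq\int_{\tau_i}^{\tau_i'}\!\!\int\zeta_i\,b(u)\,\ud W\le-M_1/2 .
\]
It follows that $\sum_iN_i\le-c''nM$ with probability bounded away from zero. But $\sum_iN_i$ is the
terminal value of a martingale with quadratic variation at most $C\Lambda^2=o(n^2M^2)$. This is a
contradiction.
\end{proof}

\subsection{The upper bound}

\begin{lemma}\label{L:upper}
Let $\kappa'>\kappa$ and $\eps\in(0,1)$. Put $z=R^{\kappa'/2\pi}$,
$\Psi(y)=\min\{y,\,z^{2-\gamma}y^{\gamma/2}\}$ and $\cN_t=R^{-2}\ip{u_t^2,\rho_R(\cdot-x)}$. Then for
large $R$, uniformly in $x$,
\[
 \E\,\Psi(\cN_0)+\E\,\Psi\big(R^{-4}\mathcal Q(R,x)\big)\le CR^{2\eps}z^{2-\gamma}.
\]
\end{lemma}
\begin{proof}
Take $x=0$. By \eqref{E:mom} and the moment assumption, $\E\cN_0^{\gamma/2}<\infty$ and
$\sup_y\E|u(0,y)|^\gamma<\infty$. Define
\begin{gather*}
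 \bar n=R^{-2}\int_0^{R^2}\E[\cN_t\mid\F_0]\,\ud t,\qquad
 \bar h=R^{-4}\int_0^{R^2}\ip{(G_t*u_0)^2,\rho_R}\,\ud t,\\
 \Gamma=R^{-4}\int_0^{R^2}\big\langle\E[1+|u_t|^\gamma\mid\F_0],\rho_R^{\gamma/2}\big\rangle\,\ud t .
\end{gather*}
Then $\bar n<\infty$ almost surely, and $\E\Gamma\le C$.

With $K_r=G_r\cdot(f*G_r)$, It\^o's isometry and the inequality $2bb'\le b^2+b'^2$ give
\[
 \E[u_t^2\mid\F_0]\le(G_t*u_0)^2+\int_0^tK_{t-s}*\E[b(u_s)^2\mid\F_0]\,\ud s .
\]
We have $\int K_r\le\min\{f(0),(4\pi r)^{-1}\}$ and $K_r\le C(1+r)^{-1}G_r$. Hence
\[
 \int_0^{R^2}\!\!\int K_r(y)\,e^{|y|/R}\,\ud y\,\ud r\le\frac{\log R}{2\pi}+C .
\]
For large $R$ we also have $b(y)^2\le\lambda^2y^2+Cz^{2-\gamma}(1+|y|^\gamma)$, where
$\lambda^2=(\kappa+\kappa')/(2\log z)$. Since
$\lambda^2(\log R)/2\pi=(\kappa+\kappa')/2\kappa'<1$, integration against $\rho_R$ and over time
yields
\begin{equation}\label{E:nbar}
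 \bar n\le C\bar h+Cz^{2-\gamma}\,\Gamma\log R .
\end{equation}

We next bound $\bar h$. The times $t\le R^{2-\eps}$ contribute at most $CR^{-\eps}\cN_0$. For later
times, the Cauchy--Schwarz inequality gives
$\sup\rho_R^{1/2}|G_t*u_0|\le CR^{\eps/2}\cN_0^{1/2}$. We bound the other factor by
$|G_t*u_0|\le\E[\,|u_t|\mid\F_0]$. With $\theta=1/(2-\gamma)$ we have
$|u|\rho_R^{1/2}=(u^2\rho_R)^{1-\theta}(|u|^\gamma\rho_R^{\gamma/2})^\theta$. So H\"older's
inequality gives
\[
 \bar h\le CR^{-\eps}\cN_0+CR^{\eps/2}\cN_0^{1/2}\,\bar n^{1-\theta}\,\Gamma^\theta .
\]
Insert this into \eqref{E:nbar} and use Young's inequality twice. We get
\[
 \bar n\le C\big(R^{-\eps}\cN_0+(R^{2\eps}\Gamma)^{2/\gamma}+z^{2-\gamma}\,\Gamma\log R\big).
\]

The function $\Psi$ is concave and subadditive, and $\Psi(sy)\le s^{\gamma/2}\Psi(y)$ for $s\le1$. By
stationarity and Jensen's inequality,
\[
 \E\Psi(\cN_0)\le\E\Psi(\bar n)\le CR^{-\eps\gamma/2}\,\E\Psi(\cN_0)+CR^{2\eps}z^{2-\gamma}.
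\]
The first term on the right is finite and can be absorbed. This bounds $\E\Psi(\cN_0)$ and
$\E\Psi(\bar n)$. To finish, note that $\E[\mathcal Q(R,0)\mid\F_0]\le CR^4(1+\bar n)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:plane}]
For $\kappa>4\pi$, the required measure was constructed in \eqref{E:U}. Now let $\kappa<\infty$, and
suppose that an invariant measure has a moment of order $\gamma\in(0,1)$. We show that $\kappa>4\pi$
and $\gamma\le1-4\pi/\kappa$. Below, $z=R^{\kappa/2\pi}$, and $\eps>0$ is arbitrarily small and may
change from line to line. We apply Lemma~\ref{L:upper} with $\kappa'$ close to $\kappa$.

Suppose first that $\kappa\le4\pi$. By Lemma~\ref{L:lower},
$R^{-4}\mathcal Q(R,0)\ge z^2R^{-\eps}$ with probability at least $c$. Since $\Psi(y)=y$ for
$y\le z^2$, Lemma~\ref{L:upper} gives $z^2\le CR^\eps z^{2-\gamma}$. This is impossible.

Suppose next that $\kappa>4\pi$. Define $R'\ge R$ by $R'^4=R^2z$. By Lemma~\ref{L:lower} at scale
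$R'$, we have $R^{-4}\mathcal Q(R',0)\ge z^2R^{-\eps}$ with probability at least $c$. Cover the
cylinder of scale $R'$ by $C(R'/R)^4=CzR^{-2}$ cylinders of scale $R$. Lemma~\ref{L:upper} and the
subadditivity of $\Psi$ give
\[
 z^2\le CR^\eps\,zR^{-2}\,z^{2-\gamma}.
\]
Since $R^2=z^{4\pi/\kappa}$, this means that $\gamma\le1-4\pi/\kappa$.
\end{proof}

\section{Uniqueness -- Proof of Theorem~\ref{T:ergodic}}\label{S:unique}

We assume again that $\alpha_*>d+2$. The main point is the following.

\begin{proposition}\label{P:order}
If $u\le u'$ are moderate solutions of \eqref{E:SHE}, then $u=u'$.
\end{proposition}

The difference $w=u'-u$ solves the equation of Lemma~\ref{L:FK}, with $g=0$ and a coefficient
$|a|\le L_b$. So its mass is conserved in the mean. We have no lower bound on $|a|$, and $w$ may have
infinite mean. We will show that, unless $w=0$, a positive amount of its mass per unit of space-time
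volume leaves for ever higher peaks and never returns. A cylinder of scale $R$ would then use up a
mass of order $R^{d+2}$, which is more than a moderate field can supply.

Fix $d+2<\alpha_1<\alpha_0<\alpha_*$, and take $\delta$ from Proposition~\ref{P:QV} with
$\alpha=\alpha_0$. Choose $\eta>0$ with $20\eta\alpha_0<\delta$ and $(1-\eta)\alpha_0>\alpha_1$. For a
large $R_0$, set
\[
 R_k=R_0^{(1+\eta)^k},\qquad M_k=R_k^{\alpha_0},\qquad T_0=0,\qquad T_{k+1}=T_k+R_k^{2-\delta/2}.
\]
We call $[T_k,T_{k+1}]$ \emph{stage} $k$. Note that $T_{k+1}\le2R_k^{2-\delta/2}$. A point $(n,x)$ is
a \emph{seed} if
\begin{equation}\label{E:seed}
 \int_{D_{R_0/2}(x)}w_n\ge M_0\quad\text{and}\quad
 \ip{|u_n|+|u_n'|,\rho_{R_k}(\cdot-x)}\le M_0^{1+\eta}+R_k^{\alpha_1}\ \text{ for all }k\ge0 .
\end{equation}

\subsection{Seeds occur}

\begin{lemma}\label{L:seed}
If $u\ne u'$ and $R_0$ is large, then $(0,0)$ is a seed with positive probability.
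\end{lemma}
\begin{proof}
By homogeneity and continuity, there are $C_1$ and an event $\Omega_0\in\F_0$ of probability $p_0>0$
on which $|u_0|,|u_0'|\le C_1$ on $D_1$, and $w_0\ge1/C_1$ on $D_{1/C_1}$.

Let $y(z)=\int_0^z\ud s/b(s)$, and let $\Theta_r(z)=y^{-1}(y(z)+r)$ be the flow of the vector field
$b$. Put $Z=M_0^{1+\eta/2}$, $K=y(Z)$ and $g=Kf/f(0)$. For large $z$ we have
$cz/\sqrt{\log z}\le b(z)\le Cz$. Hence $K\le C(\log Z)^{3/2}$, and $y^{-1}(K+r)\asymp Z$ for bounded
$r$. Also $0\le g\le K$, and $g\ge K-1$ on $D_{c/K}$. It follows that on $\Omega_0$,
\begin{equation}\label{E:Theta}
 \int\big(\Theta_gu_0-u_0\big)+\int\big(\Theta_gu'_0-u'_0\big)\le CZ,\qquad
 \int_{D_1}\big(\Theta_gu_0'-\Theta_gu_0\big)\ge\frac{cZ}{K^d\sqrt{\log Z}}\ge2M_0 .
\end{equation}

Let $u^\eps$ and $u'^{\,\eps}$ start from $u_0$ and $u_0'$, and be driven by $\dot W+\eps^{-1}g$ on
$[0,\eps]$. This is a Cameron--Martin shift, since $g$ is a multiple of $\varphi*\varphi$. So the law
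of $(u^\eps_\eps,u'^{\,\eps}_\eps)$ is equivalent to that of $(u_\eps,u'_\eps)$, which is the law of
$(u_0,u_0')$.

Condition on $\F_0$ and let $\eps\to0$. On $[0,\eps]$ the heat semigroup tends strongly to the
identity of $L^2(\rho_1)$, and the stochastic integral is $O(\sqrt\eps)$. Gronwall's lemma then shows
that $u^\eps_{r\eps}\to\Theta_{rg}u_0$ in $L^2(\Omega;L^2(\rho_1))$, uniformly in $r\in[0,1]$. The
same holds for $u'$. By \eqref{E:Theta}, on $\Omega_0$ the shifted pair satisfies the first condition
in \eqref{E:seed} with conditional probability tending to one.

By Lemma~\ref{L:FK}, $u^\eps-u\ge0$, and
\[
 \E\Big[\int(u^\eps_\eps-u_\eps)\,\Big|\,\F_0\Big]
 =\int_0^1\big\langle g,\E[b(u^\eps_{r\eps})\mid\F_0]\big\rangle\,\ud r
 \longrightarrow\int(\Theta_gu_0-u_0).
\]
The same holds for $u'$. So on $\Omega_0$, for $R_0$ large and then $\eps$ small, the total added
mass is at most $M_0^{1+\eta}$ with conditional probability at least $3/4$. Finally, $u$ and $u'$ are
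moderate. So if $R_0$ is large, then with probability at least $1-p_0/4$ we have
$\ip{|u_\eps|+|u'_\eps|,\rho_{R_k}}\le R_k^{\alpha_1}$ for all $k$. Hence the shifted pair satisfies
\eqref{E:seed} with positive probability.
\end{proof}

\subsection{Mass escapes from a seed}

Suppose that $(0,0)$ is a seed, and condition on $\F_0$. Let $v$ be the multiple of
$w_0\one_{D_{R_0/2}}$ that has total mass $M_0$. Call a path \emph{confined} if it lies in $D_{R_k}$
during stage $k$, for each $k$. Define
\[
 m_t=\int v(x)\,\mathbf E_{0,x}\big[\cE^a_{0,t}(B);\ B\text{ is confined up to time }t\big]\ud x .
\]
This is a continuous supermartingale, and $m_t\le\int_{D_{R_k}}w_t$ during stage $k$. Let
\[
 H_k=\Big\{\inf_{[T_k,T_{k+1}]}m>M_k^{1-\eta}\Big\},\qquad E_0=\Omega,\qquad
 E_{k+1}=E_k\cap H_k\cap\{m_{T_{k+1}}\ge M_{k+1}\}.
\]

\begin{lemma}\label{L:escape}
If $R_0$ is large, then $\E[m_{T_k};E_k]\ge M_0/2$ for all $k$.
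\end{lemma}
\begin{proof}
Markov's inequality gives $\P(E_k)\le M_0/M_k$. Let $V^+$ and $V^-$ start from $\psi^+(u_0')$ and
$\psi^-(-u_0)$. Then $w\le C(1+V^++V^-)$. Put $n^k_t=\ip{V^+_t+V^-_t,\rho_{R_k}}$.

\medskip\noindent\textbf{Step 1: the surroundings stay small on $E_k$.}
We claim that
\begin{equation}\label{E:surround}
 \E\big[n^k_{T_k};E_k\big]\le CM_0^{1+\eta}.
\end{equation}
Expand $V^\pm$ as in Lemma~\ref{L:FK}. For a path $B$ started at time $s$, let $j$ be the first stage
before $k$ during which $B$ visits $D_{R_j+1}$. Let $j=k$ if there is no such stage. Up to time $T_j$,
the path $B$ is at distance at least one from every confined path. Write $\cE$ for its weight in the
expansion of $V^\pm$. Since $E_k\subset E_j\in\F_{T_j}$, \eqref{E:orth} gives
\[
 \E\big[\cE_{s,T_k}(B);E_k\big]\le\E\big[\cE_{s,s\vee T_j}(B);E_j\big]\le
 M_j^{-1}\,\E\big[\cE_{s,s\vee T_j}(B)\,m_{T_j}\big]\le\frac{M_0}{M_j}.
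\]
A path with index $j<k$ starts before time $T_{j+1}\le R_j^2$, and a path from $x$ has this index
with probability at most $C\rho_{R_j}(x)$. For $j=k$ we use $G_t*\rho_{R_k}\le C\rho_{R_k}$ instead.
By \eqref{E:seed}, the left side of \eqref{E:surround} is at most
\[
 C\sum_{j\le k}\frac{M_0}{M_j}\big(n^j_0+R_j^{d+2}\big)\le
 C\sum_{j\le k}\frac{M_0}{M_j}\big(M_0^{1+\eta}+R_j^{\alpha_1}\big)\le CM_0^{1+\eta}.
\]

\medskip\noindent\textbf{Step 2: $H_k$ is unlikely.}
Let $\Lambda=M_k^{1+3\eta}$. By \eqref{E:max} and \eqref{E:surround}, the probability that $E_k$
occurs and $n^k$ reaches $\Lambda$ during stage $k$ is at most $CM_0^{1+\eta}/\Lambda$.

Let $\tau$ be the first time in stage $k$ at which $m\le M_k^{1-\eta}$ or $n^k\ge\Lambda$. Let
$\tau=T_{k+1}$ if there is no such time. Before $\tau$, one of $V^\pm$ has mass at least
$cM_k^{1-\eta}$ in $D_{R_k}$. The martingale parts of $\ip{V^\pm,\rho_{R_k}}$ change by at most
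$C\Lambda$ on $[T_k,\tau]$. So the conditional expectation of $Q^\pm_{R_k}[T_k,\tau]$ is at most
$C\Lambda^2$. Corollary~\ref{C:occ} now gives
\[
 \P(\tau=T_{k+1}\mid\F_{T_k})\le CR_k^{-\delta/2}M_k^{8\eta}\le CM_k^{-2\eta}.
\]
Since $M_{k+1}=M_k^{1+\eta}$, the two estimates together give
\begin{equation}\label{E:Hk}
 M_{k+1}\,\P(E_k\cap H_k)\le CM_0^{1+\eta}M_k^{-2\eta}+CM_0M_k^{-\eta}\le CM_0M_k^{-\eta}.
\end{equation}

\medskip\noindent\textbf{Step 3: the losses are summable.}
In passing from $\E[m_{T_k};E_k]$ to $\E[m_{T_{k+1}};E_{k+1}]$ we lose three terms. The paths that
cease to be confined carry at most $CM_0\exp(-cR_k^{\delta/2})$. By optional stopping, the event
$E_k\setminus H_k$ carries at most $M_k^{1-\eta}\,\P(E_k)\le M_0M_k^{-\eta}$. The event
$E_k\cap H_k\cap\{m_{T_{k+1}}<M_{k+1}\}$ carries at most the quantity in \eqref{E:Hk}. For large
$R_0$, the sum of these losses over all $k$ is less than $M_0/2$.
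\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:order}]
Suppose that $u\ne u'$, and fix $R_0$ so that both lemmas apply. Let $R\ge R_0$, and choose $l$ with
$T_l>R^2$. On the space of paths over $[0,R^2+T_l]$, consider the random measure
\[
 \Pi(\ud B)=\int w_0(x)\,\cE^a_{0,R^2+T_l}(B)\,\mathbf P_{0,x}(\ud B)\,\ud x .
\]
Let $\mathcal I$ be the set of integer points $(n,x)$ in $[0,R^2]\times D_R$. If $(n,x)\in\mathcal I$
is not a seed, put $F_{n,x}=0$. If it is a seed, translate the construction preceding
Lemma~\ref{L:escape} to $(n,x)$. Let $F_{n,x}(B)$ be the factor
$M_0/\int_{D_{R_0/2}(x)}w_n\le1$ times the indicator of the following event: $B_n\in D_{R_0/2}(x)$,
the path is confined up to time $n+T_l$, and $E_l$ occurs. Lemmas~\ref{L:FK} and~\ref{L:escape},
together with the martingale property of $\cE^a$, give
\begin{equation}\label{E:count}
 \E\Big[\int F_{n,x}\,\ud\Pi\ \Big|\ \F_0\Big]\ge\frac{M_0}2\,\P\big((n,x)\text{ is a seed}\mid\F_0\big).
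\end{equation}

We claim that a path is counted only a bounded number of times. Suppose that $F_{n,x}(B)>0$ and
$F_{n',x'}(B)>0$, where $n'-n\in[T_k,T_{k+1})$. Then $|x-x'|\le2R_k$. The event $H_k$ for the first
seed gives $\int_{D_{R_k}(x)}w_{n'}\ge M_k^{1-\eta}$. Condition \eqref{E:seed} for the second seed
then forces
\[
 cM_k^{1-\eta}\le M_0^{1+\eta}+R_k^{\alpha_1}.
\]
Since $(1-\eta)\alpha_0>\alpha_1$, this bounds $k$, and hence it bounds $n'-n$ and $|x-x'|$. Therefore
\[
 \sum_{\mathcal I}F_{n,x}(B)\le C\,\one\{B\text{ visits }D_{2R}\text{ before time }R^2\},
\]
with $C$ independent of $R$. Summing \eqref{E:count} gives
\[
 \sum_{\mathcal I}\P\big((n,x)\text{ is a seed}\mid\F_0\big)\le C\ip{w_0,\rho_R}.
\]
The left side is at most $CR^{d+2}$. By Lemma~\ref{L:seed}, its mean is at least $cR^{d+2}$. So
$\ip{w_0,\rho_R}\ge c'R^{d+2}$ with probability bounded away from zero. This contradicts
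$\iota(w)<d+2$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{T:ergodic}]
(a) Existence was shown in \eqref{E:U}. Let $u$ be any moderate solution driven by the same noise as
$U$. Then $h=\max\{u,U\}$ is a moderate subsolution. Lemma~\ref{L:mono} gives a moderate solution
$u'\ge h$. Proposition~\ref{P:order} then gives $u=u'=U$. Thus $U$ is the only moderate solution.

Now take a homogeneous invariant measure with a moment of order $\gamma\in(0,1)$. Realize it as the
marginal of a stationary homogeneous solution $u$ on $\R\times\R^d$. We must show that $u$ is
moderate.

We first check that $\iota(u)<\alpha_*$. If $\alpha_*=\infty$, this follows from
$\iota(u)\le d/\gamma$. Otherwise (A) holds with $\kappa<\infty$. Apply Lemma~\ref{L:upper} with
$\eps$ small, and use Markov's inequality. It shows that $\P(\cN_0>z^{2-\gamma/2})$ decays like a
power of $R$. Since $\ip{|u_0|,\rho_R}\le CR^2\cN_0^{1/2}$, we get
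\[
 \iota(u)\le2+\Big(1-\frac\gamma4\Big)\frac{\kappa}{2\pi}<\alpha_* .
\]
Let $\iota_0=\max\{d+2,\iota(u)\}$. By \eqref{E:Vpm}, stationarity, Proposition~\ref{P:tight} and
Lemma~\ref{L:index}, we have $\iota(u)<\iota_0$. This means that $\iota(u)<d+2$. So $u=U$.

(b) By \eqref{E:mom}, $\sup_y\E\,u(1,y)^2<\infty$. Recall the supersolutions $h^J=\psi^{-1}(V^J)$. By
\eqref{E:neg} and Lemma~\ref{L:dom}(ii), as $J\to\infty$ we have $h^J_1(0)\to\infty$ in probability
and $\E\,h^J_1(0)_-\to0$. Hence
\[
 \eps_J\coloneqq\sup_y\E\big(u(1,y)-h^J_1(y)\big)_+\longrightarrow0 .
\]
By \eqref{E:L1}, $\E\big(u_t(x)-u_t^{1,h^J}(x)\big)_+\le\eps_J$ for all $t\ge1$ and all $x$. For fixed
$J$, Lemma~\ref{L:mono}, part (a) and stationarity show that
$\ip{|u^{1,h^J}_t-U_t|,\rho_R}\to0$ in probability as $t\to\infty$. So
$\ip{(u_t-U_t)_+,\rho_R}\to0$ in probability for every $R$. The same argument applied to $-u$ handles
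the negative part.

Finally, $G_1*|h|\le C\ip{|h|,\rho_R}/\rho_R$. Taking $R>2/a$ and using \eqref{E:L2}, we obtain
convergence in $L^2_\rho$.
\end{proof}

\section{Discussion and examples}\label{S:disc}

\begin{example}[The planar transition]
Let $d=2$ and
\[
 b(z)=\sqrt{\frac{2\kappa\,(1+z^2)}{\log(2+z^2)}} .
\]
For $0<\kappa\le4\pi$, including the critical value, no invariant measure has a fractional moment.
For $\kappa>4\pi$, all solutions with bounded or Dirac initial data converge in law to one measure
$\nu$. Its critical moment exponent $1-4\pi/\kappa$ is less than one. In particular $\nu$ has
infinite mean, so it cannot be reached by a uniform bound on second moments.
\end{example}

\begin{example}[From a continuum of equilibria to a single one]
Let $b(z)=\lambda\sqrt{1+z^2}$. If $d\ge3$ and $\lambda$ is small, there is a homogeneous invariant
measure for each value of the mean~\cite{JKKM}. If $\lambda>\lambda_c$, Theorem~\ref{T:ergodic} shows
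that there is exactly one with a fractional moment. If $d=2$, then $\kappa=\infty$, and existence,
uniqueness and attraction hold for every $\lambda>0$. The same conclusions for large or planar noise
hold when $b$ is changed arbitrarily on a bounded set, as long as it stays positive and Lipschitz.
\end{example}

\begin{remark}[Coefficients without a limit]
Apart from the check that $\iota(u)<\alpha_*$, Sections~\ref{S:QV}, \ref{S:tight} and~\ref{S:unique}
use only the lower bound in (A). So if $d=2$ and $\liminf b(z)^2z^{-2}\log|z|>4\pi$, then
Theorem~\ref{T:ergodic} remains true, with uniqueness among homogeneous invariant measures of growth
index less than $4$.
\end{remark}

\begin{remark}[What is not proved]
Theorem~\ref{T:plane} does not cover $\kappa=0$. It also leaves open the existence of invariant
measures with no fractional moment. The heuristic in the Introduction suggests that these could
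appear at $\kappa=4\pi$, depending on lower order terms in $b$. For $d\ge3$, some lower bound on the
growth of $b$ is needed for uniqueness, by~\cite{JKKM}, but we do not prove that $\lambda_c$ is the
best one. For lattice polymers, the very strong disorder threshold is known to coincide with the end
of the weak disorder phase~\cite{JL}, which suggests that it is. Finally, our proofs use the
smoothness and the finite range of the covariance, and the more singular or long-range noises allowed
in~\cite{CE} are not treated here.
\end{remark}

\end{document}
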